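\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\X}{{\sf X}}
\newcommand{\A}{{\sf A}}
\newcommand{\M}{{\cal M}}
\newcommand{\Z}{{\cal Z}}
\newcommand{\T}{{\cal T}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bmu}{\overline{\mu}}

\title{Floating-Point Methods for Markov Decision Processes\\
and Application to Kullback--Leibler Control Cost\\
and Undiscounted Stochastic Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that a Markov decision process (MDP) can be solved to accuracy $\eps$ in polynomially many \emph{bit} operations even when its transition probabilities are given in floating point, with exponents written in binary. The running time is polynomial in $\log(1/\eps)$ and in $\log\log(1/p)$, where $p$ is the smallest non-zero transition probability. No bound on mixing times is needed. The result covers ordinary MDPs, and also Kullback--Leibler control cost with randomness from nature. The main step is a combinatorial scaling. For a model with $d$ states, $d-1$ rounds of bottleneck-path computation determine the largest possible steady-state frequency of every action, up to a factor that depends only on the size of the model.

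The algorithm is applied to zero-sum stochastic games with simultaneous moves and ordinary rational data. Approximation of the \emph{undiscounted} value is shown to be in PPAD, and the associated gap problem is in $\mathrm{NP}\cap\mathrm{coNP}$. Earlier upper bounds required an NP oracle, even for reachability games.
\end{abstract}

\section{Introduction}
\label{s:intro}

The subject of this paper is the effect of numerical conditioning on the cost of average-reward optimal control. Bu\v{s}i\'c and Meyn \cite{BM} showed that the relative value functions of a family of MDPs, indexed by a scalar $\zeta$, solve an ordinary differential equation (ODE). Its vector field is evaluated by solving Poisson's equation. They applied the ODE to Kullback--Leibler (K-L) control cost with randomness from nature, where the eigenvector method of Todorov \cite{Tod} is not available. They closed by observing that the efficiency of the approach would depend on the sensitivity of the ODE.

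This sensitivity can be arbitrarily bad. If nature moves the state between two regions with probability $p$ per step, then the solution to Poisson's equation is typically of order $1/p$. Even with benign probabilities, the solution to the ODE can oscillate exponentially often (Section~\ref{s:example}). The question taken up here is how much of this ill-conditioning is inherent in the control problem.

\subsection{Background}

Linear programming \cite{Manne,Put} solves an MDP in time polynomial in the number of digits of its data, and hence in $\log(1/p)$. There is a strongly polynomial algorithm for a fixed discount factor \cite{Ye}, and one for all linear programs has recently been announced \cite{LP}. Such bounds count \emph{exact} arithmetic operations. When $p=2^{-2^n}$ the operands have exponentially many digits, and no polynomial-time simulation of exact arithmetic on such numbers is known \cite{ABKM}. Used as black boxes, these algorithms therefore do not remove the dependence on $\log(1/p)$ from the bit complexity.

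Without control there is no such difficulty. The invariant distribution of a Markov chain is insensitive to small \emph{relative} changes in the transition probabilities \cite{FW,OC}, and it can be computed without subtraction \cite{GTH}. Floating-point arithmetic with a short mantissa is enough. The insensitivity extends to MDPs and games \cite{Solan}, but the algorithm does not, since the comparison of two actions involves cancellation.

This gap has been an obstacle in the theory of stochastic games. Approximating the value of a discounted game \cite{Shapley} is in PPAD \cite{EY}. The undiscounted value exists \cite{MN}, but good strategies may need doubly-exponentially small probabilities \cite{HKM}. Frederiksen and Miltersen \cite{FM} proposed writing such strategies in floating point, and so placed the approximation problem for reachability games in TFNP[NP]. Bounds of the same type were later obtained for long-run average payoff \cite{BIT} and for related objectives \cite{ACSS}. The NP oracle is there to check a best response to a floating-point strategy, that is, to solve an MDP with floating-point transition probabilities. To our knowledge these are the best previous bounds. Recent algorithms for turn-based games, such as \cite{OpenAI}, concern a setting in which pure strategies suffice and this difficulty is absent.

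\subsection{Contributions}

There are three main results.
\begin{enumerate}
\item \emph{Scaling.} Using only integer arithmetic on exponents, the set of occupation measures of an MDP is rescaled so that it is accurately described by a polytope with short coefficients. Their length does not depend on the transition probabilities (Theorems~\ref{t:scale} and~\ref{t:polytope}).

\item \emph{Control.} MDPs with floating-point data, with or without K-L cost, can be solved to accuracy $\eps$ in bit time polynomial in the input length and $\log(1/\eps)$ (Theorems~\ref{t:KL} and~\ref{t:general}). As in \cite{BM}, an entire family is treated together: one scaling serves every reward function and every $\zeta$.

\item \emph{Games.} Approximating the undiscounted value of a zero-sum stochastic game is in PPAD (Theorem~\ref{t:value}). The NP oracle is thus removed, and the bound of \cite{EY} for discounted games extends to the undiscounted case.
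\end{enumerate}

Several ingredients are borrowed. Lemma~\ref{t:repair} is a form of the perturbation bounds in \cite{FW,OC,Solan}. Comparing the largest flows into and out of a cut is the idea behind max-balancing \cite{SS}. Coordinate-wise maxima of a polytope are used as a proxy for its center in \cite{ADLNV}, and maximum-weight spanning trees are a familiar preconditioner \cite{MOT}. The use of floating-point strategies as certificates is from \cite{FM}. The key new fact is that the bottleneck iteration may be stopped after $d-1$ rounds.

Section~\ref{s:mdp} introduces the model and the scaling. Section~\ref{s:KL} contains the application to optimal control, and Section~\ref{s:games} the application to games. Open questions are collected in Section~\ref{s:conc}, and the remaining proofs are in the Appendices.

\section{Scaling for MDPs}
\label{s:mdp}

\subsection{MDP model}

The state space $\X$ has $d\ge2$ elements. Each state $x$ has a non-empty set of actions $\A(x)$. These sets are disjoint, their union $\A$ has $m$ elements, and $x(a)$ denotes the state to which $a$ belongs. After action $a$, nature draws the next state from the probability mass function (pmf) $Q(a,\cdot)$.

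A \emph{floating-point number} is either zero or of the form $s2^e$, where the positive rational $s$ and the integer $e$ are written in binary. A pmf is specified by floating-point weights, which are understood to be divided by their sum. Throughout, \emph{polynomial time} means a number of bit operations polynomial in the input length and the logarithm of the reciprocal accuracy.

Sums, products and quotients of positive floating-point numbers can be computed to any relative accuracy in polynomial time. Their logarithms can be computed to any absolute accuracy. The algorithms below access $Q$ only through its zero pattern and such relative approximations, and access rewards only through absolute approximations. They consequently apply also when $Q$ is given by subtraction-free expressions in floating-point numbers.

The following assumption is in force except in Theorem~\ref{t:general}.

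\smallskip\noindent
\textbf{Irreducibility.} The directed graph with an edge $x\to y$ whenever $Q(a,y)>0$ for some $a\in\A(x)$ is strongly connected.
\smallskip

For $\nu\colon\A\to\mathbb{R}_+$ and $S\subset\X$, denote
\[
\nu(x)=\sum_{a\in\A(x)}\nu(a),\qquad |\nu|=\sum_a\nu(a),\qquad
F_\nu(S)=\sum_{a\,:\,x(a)\in S}\nu(a)Q(a,S^c).
\]
The last quantity is the flow out of $S$. For $\rho\ge1$, the vector $\nu$ is called \emph{$\rho$-balanced} if $F_\nu(S)\le\rho F_\nu(S^c)$ for every $S$. The polytope of occupation measures is
\[
\M=\{\mu\ge0 : |\mu|=1,\ \mu\text{ is $1$-balanced}\}.
\]
A strictly positive $\nu$ defines the randomized policy $R_\nu(a)=\nu(a)/\nu(x(a))$. The resulting chain is irreducible. If $\pi$ is its invariant pmf, then $\mu_\nu(a)=\pi(x(a))R_\nu(a)$ belongs to $\M$.

\begin{lemma}
\label{t:repair}
\begin{enumerate}
\item If $\nu>0$ is $\rho$-balanced, then $\rho^{-d}\nu/|\nu|\le\mu_\nu\le\rho^d\nu/|\nu|$.
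\item If $Q$ and $Q'$ agree entrywise within a factor $\rho$, then each occupation measure for $Q$ agrees entrywise within a factor $\rho^{2d}$ with some occupation measure for $Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\mu_\nu(a)=\gamma(x(a))\nu(a)$, with $\gamma(x)=\pi(x)/\nu(x)$. Order the states so that $\gamma_1\le\dots\le\gamma_d$, and let $S$ consist of the states after the $i$th. Then
\[
\gamma_{i+1}F_\nu(S)\le F_{\mu_\nu}(S)=F_{\mu_\nu}(S^c)\le\gamma_iF_\nu(S^c)\le\rho\,\gamma_iF_\nu(S).
\]
Irreducibility gives $F_\nu(S)>0$, so that $\gamma_d\le\rho^{d-1}\gamma_1$. Since $|\mu_\nu|=1$ we also have $\gamma_1\le1/|\nu|\le\gamma_d$, and (i) follows.

A strictly positive occupation measure for $Q$ is $\rho^2$-balanced for $Q'$, so (ii) follows from (i) in this case. The general case follows by density and compactness.
\end{proof}

A special case will be used repeatedly. Suppose that $\nu>0$ is $(1+\delta)$-balanced, and that $\bigl||\nu|-1\bigr|\le\delta\le1/(2d)$. Then the ratio $\nu/\mu_\nu$ lies between $e^{-2d\delta}$ and $e^{2d\delta}$, and hence
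\begin{equation}
|\nu(a)-\mu_\nu(a)|\le4d\delta\,\mu_\nu(a),\qquad a\in\A .
\label{e:repair}
\end{equation}

\subsection{Scaling algorithm}

The natural unit for the variable $\mu(a)$ is its largest possible value,
\[
\bmu(a)=\max\{\mu(a):\mu\in\M\}>0 .
\]
Computing this number is itself an average-reward problem. Its order of magnitude, however, can be found combinatorially.

Compute $q(a,y)$, zero or a power of two, so that $q\le Q\le4q$. Let $C$ be the power of two in $[4md,8md)$. Starting from $u_0\equiv1$, perform the following steps for $k=0,\dots,d-2$.
\begin{itemize}
\item[1.] For $x\ne y$, give the edge $x\to y$ the weight $w_k(x,y)=\max_{a\in\A(x)}u_k(a)q(a,y)$.
\item[2.] For $x\ne y$, let $\beta_k(y,x)$ be the maximum, over directed paths from $y$ to $x$, of the smallest edge weight on the path.
\item[3.] With the inner minimum taken over $y\ne x(a)$ such that $q(a,y)>0$, set
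\[
u_{k+1}(a)=\min\Bigl\{u_k(a),\ \min_y\frac{C\beta_k(y,x(a))}{q(a,y)}\Bigr\}.
\]
\end{itemize}
All non-zero quantities are powers of two. The algorithm therefore consists of $O(d^4+md^2)$ additions and comparisons of integer exponents. Since $\min u_{k+1}\ge(\min u_k)(\min_{q>0}q)$, these exponents have polynomial length.

The iteration need not have converged when it is stopped. The next result shows that this does not matter.

\begin{theorem}
\label{t:scale}
The vector $u=u_{d-1}$ satisfies
\[
\bmu(a)\le u(a)\le K\bmu(a),\qquad a\in\A,\qquad\text{where } K=(33md^3)^d .
\]
\end{theorem}

\begin{proof}
For the first inequality, fix $\mu\in\M$ and suppose that $\mu\le u_k$, as is true for $k=0$. Take an action $a$ and a state $y\ne x(a)$ with $q(a,y)>0$, and write $\beta=\beta_k(y,x(a))$. Let $S$ be the set of states that cannot be reached from $y$ along edges of weight greater than $\beta$. Then $x(a)\in S$ and $y\notin S$, and each edge from $S^c$ to $S$ has weight at most $\beta$. Consequently,
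\[
\mu(a)q(a,y)\le F_\mu(S)=F_\mu(S^c)\le4md\,\beta\le C\beta .
\]
This shows that $\mu\le u_{k+1}$.

For the second inequality, fix $b\in\A$ and write $g=\bmu(b)$. By linear programming duality there is a relative value function $h\colon\X\to\mathbb{R}$ satisfying
\begin{equation}
\ind\{a=b\}+\sum_yQ(a,y)h(y)\le h(x(a))+g,\qquad a\in\A .
\label{e:dual}
\end{equation}
Label the states so that $h(x_1)\le\dots\le h(x_d)$, and denote $S_i=\{x_1,\dots,x_i\}$ and $\Delta_i=h(x_{i+1})-h(x_i)$ for $i<d$. For $a\in\A(x_j)$, the mean upward and downward movements of $h$ are
\[
h^+(a)=\sum_{i\ge j}\Delta_iQ(a,S_i^c),\qquad h^-(a)=\sum_{i<j}\Delta_iQ(a,S_i).
\]
In this notation \eqref{e:dual} becomes
\begin{equation}
\ind\{a=b\}+h^+(a)\le g+h^-(a).
\label{e:updown}
\end{equation}
With $\Lambda=1+4Cd^2$, we prove by induction on $j$ that
\begin{equation}
u_{j-1}(a)\bigl[\ind\{a=b\}+h^+(a)\bigr]\le\Lambda^{j-1}g,\qquad a\in\A(x_j).
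\label{e:induction}
\end{equation}
For $j=1$ this is \eqref{e:updown}, because $h^-(a)=0$.

Let $j\ge2$, $a\in\A(x_j)$, $i<j$ and $y\in S_i$. Step~3 gives $u_{j-1}(a)Q(a,y)\le4C\beta_{j-2}(y,x_j)$. Every path from $y$ to $x_j$ must leave $S_i$. Hence there are $l\le i$, $a'\in\A(x_l)$ and $y'\notin S_i$ such that
\[
\beta_{j-2}(y,x_j)\le u_{j-2}(a')Q(a',y').
\]
We have $\Delta_iQ(a',y')\le h^+(a')$ because $i\ge l$, and $u_{j-2}\le u_{l-1}$ because the iterates are non-increasing. The induction hypothesis for $x_l$ then gives
\[
\Delta_i\,u_{j-1}(a)Q(a,y)\le4C\,u_{l-1}(a')h^+(a')\le4C\Lambda^{j-2}g .
\]
Summing over the at most $d^2$ pairs $(i,y)$ yields $u_{j-1}(a)h^-(a)\le4Cd^2\Lambda^{j-2}g$. Multiplying \eqref{e:updown} by $u_{j-1}(a)\le1$ now establishes \eqref{e:induction}.

On taking $a=b$ we obtain $u(b)\le\Lambda^{d-1}g$. Finally, $\Lambda\le33md^3$.
\end{proof}

The function $h$ appears only in the analysis. Each round of the algorithm accounts for one more of its level sets, whatever these may be.

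\subsection{A polytope with short coefficients}

For each action choose an element of $\M$ that attains $\bmu(a)$, and let $\mu^\circ$ be the average of these $m$ measures. Theorem~\ref{t:scale} gives
\begin{equation}
\mu^\circ\ge u/(mK).
\label{e:center}
\end{equation}
The variables are now changed to $z(a)=\mu(a)/u(a)$. The product $uz$ is understood entrywise.

\begin{theorem}
\label{t:polytope}
Let $\delta\le1/(2d)$ be a power of two, and set $\theta=\delta/(mK)$. One can compute in polynomial time a full-dimensional polytope $\Z\subset[\theta,1]^m$, defined within this box by $2d$ inequalities with coefficients of $O(d\log m+\log(1/\delta))$ bits, with the following properties.
\begin{enumerate}
\item For each $z\in\Z$, the vector $\nu=uz$ is $(1+\delta)$-balanced, and $\bigl||\nu|-1\bigr|\le\delta$.
\item For each $\mu\in\M$ there is $z\in\Z$ such that $uz=(1-\delta)\mu+\delta\mu^\circ$.
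\end{enumerate}
\end{theorem}

The proof is given in Appendix~\ref{a:polytope}. The usual invariance constraints, one for each state, cannot be rounded safely: an error that is negligible at one state may exceed the entire flow between two metastable regions. They are replaced by one constraint for each edge of a spanning tree, normalized by the size of the flow across the corresponding cut.

\section{MDPs with Kullback--Leibler Cost}
\label{s:KL}

\subsection{Assumptions and notation}

We are given rational rewards $r(a)$, a rational weight $\kappa\ge0$, and a strictly positive nominal policy $R_0$ in floating point. For $\nu\ge0$ define
\[
\Phi(\nu)=\sum_a\nu(a)\Bigl[r(a)-\kappa\log\frac{\nu(a)}{\nu(x(a))R_0(a)}\Bigr],
\]
where terms with $\nu(a)=0$ vanish. This function is concave, by joint convexity of K-L divergence. The average reward of the policy $R_\nu$, net of control cost, is $\eta(R_\nu)=\Phi(\mu_\nu)$. The optimal average reward is
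\[
\eta^*=\max_{\mu\in\M}\Phi(\mu);
\]
see \cite[Section~3]{BM}, and \cite{Put} for the ordinary MDP obtained when $\kappa=0$.

The model of \cite{BM} is the following special case. The state is $x=(x_u,x_n)$, and an action at $x$ is a choice of $x_u'$ with positive nominal probability. Nature then draws $x_n'$ from $Q_0(x,\cdot)$. The reward is $r(a)=\zeta\,{\cal U}(x(a))$, and $\kappa=1$.

\subsection{Optimal control}

\begin{theorem}
\label{t:KL}
There is a deterministic algorithm that, given $\eps>0$, computes in polynomial time a rational number $\hat\eta$ and a floating-point policy $R$ such that
\[
|\hat\eta-\eta^*|\le\eps,\qquad \eta(R)\ge\eta^*-\eps .
\]
\end{theorem}

The algorithm maximizes $\Phi(uz)$ over $z\in\Z$ and returns the policy with weights $uz$. The vector $u$ depends only on $Q$, and $\Z$ only on $Q$ and $\delta$. Both can be reused for every $\zeta$ in a given interval.

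Without control cost, the irreducibility assumption can be dropped. For a policy and a discount rate $\lambda$, the normalized discounted reward from $x$ is
\[
v_\lambda(x)=\lambda\sum_{t\ge0}(1-\lambda)^t\,{\sf E}_x[r(a_t)] .
\]

\begin{theorem}
\label{t:general}
Consider any MDP with floating-point transition probabilities, $\kappa=0$, and a given initial state. The criterion is either the average reward, or the discounted reward with a floating-point rate $\lambda\in(0,\tfrac12]$. The optimal value can be computed within $\eps$ in polynomial time, along with a deterministic stationary policy that is $\eps$-optimal from the initial state.
\end{theorem}

This includes maximization of the probability of reaching a target. Both theorems are proved in Appendix~\ref{a:control}.

\subsection{Example: oscillation of the ODE}
\label{s:example}

The following example explains why the algorithm does not follow the solution of the ODE in $\zeta$. It is based on the tent-map construction familiar from \cite{Tel}.

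Take $\kappa=1$, with states $s$, $f_0,\dots,f_k$ and $g_0,\dots,g_k$. From $s$ the chain stays put with probability $\frac12$, and moves to $f_k$ or $g_k$ with probability $\frac14$ each. The states $f_0$ and $g_0$ lead to $s$. At $f_{j+1}$ there are two actions, equally likely under $R_0$, which lead to $f_j$ and $g_j$ respectively. At $g_{j+1}$ nature chooses between $f_j$ and $g_j$ with equal probability. The reward is $\zeta$ at $f_0$, is $8^{k-j}$ at $g_j$ for $j\ge1$, and is zero elsewhere.

The optimality equation is
\[
h(x)+\eta^*=\log\sum_{a\in\A(x)}R_0(a)\exp\Bigl(r(a)+\sum_yQ(a,y)h(y)\Bigr).
\]
The differences $D_j=h(f_j)-h(g_j)$ thus satisfy
\[
D_0=\zeta,\qquad D_{j+1}=\log\cosh(D_j/2)-8^{k-j-1}.
\]
If $D_j=0$ then $D_{j+1}=-8^{k-j-1}$, and if $|D_j|=8^{k-j}$ then $D_{j+1}\ge8^{k-j-1}$. Each crossing of $[-8^{k-j},8^{k-j}]$ by $D_j$ therefore produces two crossings of the next interval by $D_{j+1}$.

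The optimal policy moves from $f_k$ to $f_{k-1}$ with probability $1/(1+e^{-D_{k-1}})$. As $\zeta$ runs over $[-8^k,8^k]$, this probability crosses $[0.001,0.999]$ at least $2^{k-1}$ times. Any method that tracks the optimal policy along this interval needs exponentially many steps, although the model has only $2k+3$ states and its data have $O(k)$ bits each.

\section{Stochastic Games}
\label{s:games}

At each state $x$, each of $N$ players chooses an action from a finite set, and the choices are simultaneous. The state and the joint action determine a rational reward in $[-1,1]$ for each player, and a pmf for the next state. These data are listed explicitly. A profile of stationary strategies is an \emph{$\eps$-equilibrium} at discount rate $\lambda$ if no player can raise their normalized discounted reward by more than $\eps$, from any initial state.

\begin{theorem}
\label{t:Nash}
Suppose that the transition probabilities and the discount rate $\lambda\in(0,\tfrac12]$ are given in floating point, and $\eps$ in binary. An $\eps$-equilibrium in floating-point strategies of polynomial length exists, and the problem of finding one is in PPAD.
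\end{theorem}

The proof is in Appendix~\ref{a:games}; here is the idea. Strategies are described by the logarithms of their weights, since payoffs are stable in these coordinates. Near-best responses form a convex set in different coordinates, those of occupation measures. The two descriptions are compatible because every response computed from $\Z$ lies between $\theta\bmu$ and $K\bmu$. Responses to nearby strategies can then be averaged without losing control of their logarithms.

Consider now two-player zero-sum games with ordinary rational data. Let $v^*_\lambda$ denote the discounted value. The limit $v^*=\lim_{\lambda\downarrow0}v^*_\lambda$ exists and is the value of the undiscounted game \cite{MN}. Reachability games are a special case. We require the following consequence of the quantitative bounds in \cite{HKLMT}; see also \cite{OB}.

\begin{proposition}[\cite{HKLMT,OB}]
\label{t:rate}
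There is a polynomial $\mathsf p$ such that, for each zero-sum game with rational data of total length $L$, and each integer $k\ge1$,
\[
\max_x|v^*_\lambda(x)-v^*(x)|\le2^{-k}\qquad\text{for }\lambda=2^{-2^{\mathsf p(L+k)}} .
\]
\end{proposition}

\begin{theorem}
\label{t:value}
For a zero-sum stochastic game with rational data, a state $x$, and $\eps>0$ in binary:
\begin{enumerate}
\item The problem of computing $v^*(x)$ within $\eps$ is in PPAD.
\item Given a rational $\omega$, the promise problem of distinguishing $v^*(x)\ge\omega+\eps$ from $v^*(x)\le\omega-\eps$ is in $\mathrm{NP}\cap\mathrm{coNP}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\lambda$ from Proposition~\ref{t:rate} so that $|v^*_\lambda(x)-v^*(x)|\le\eps/8$. This is a floating-point number of polynomial length.

Theorem~\ref{t:Nash} provides an $(\eps/8)$-equilibrium at rate $\lambda$. Its payoff from $x$ is within $\eps/8$ of $v^*_\lambda(x)$. This payoff can be computed within $\eps/8$ by Theorem~\ref{t:general}, applied with one action per state. This proves (i).

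For (ii), a certificate of the first alternative is a floating-point strategy for the maximizer. The verifier uses Theorem~\ref{t:general} to compute, within $\eps/8$, the discounted payoff from $x$ under the opponent's best response. It accepts if the result is at least $\omega$. If $v^*(x)\ge\omega+\eps$, the equilibrium strategy guarantees $v^*_\lambda(x)-\eps/4$ and is accepted. If $v^*(x)\le\omega-\eps$, no strategy guarantees more than $v^*_\lambda(x)\le\omega-7\eps/8$, and all are rejected. The second alternative is certified by exchanging the players.
\end{proof}

\section{Conclusions}
\label{s:conc}

Poisson's equation and the ODE built on it can be extremely sensitive, yet near-optimal control is not. After a scaling that uses only the exponents of the transition probabilities, the required working precision does not depend on how rare the transitions are.

The results have limits. They provide near-optimal values and policies, but not the relative value function, which can be ill-conditioned. The polynomial running times have not been optimized. For games, Theorem~\ref{t:value} gives efficiently checkable certificates and not an efficient algorithm. It would be interesting to know whether the scaling can be carried out for two opposing players at once, as a step toward a polynomial-time algorithm for the undiscounted value.

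\appendix
\begin{center}\textbf{\large Appendices}\end{center}

\section{Construction of the polytope}
\label{a:polytope}

\begin{proof}[Proof of Theorem~\ref{t:polytope}]
Let $w(x,y)=\max_{a\in\A(x)}u(a)q(a,y)$, and give the unordered pair $\{x,y\}$ the weight $\max\{w(x,y),w(y,x)\}$. Compute a spanning tree $\T$ of maximum weight. For $e\in\T$, let $W_e>0$ be its weight, and let $S_e$ be one of the two components of $\T-e$. By maximality, every pair separated by $S_e$ has weight at most $W_e$. Define
\[
c_e(a)=
\begin{cases}
\phantom{-}u(a)Q(a,S_e^c)/W_e, & x(a)\in S_e,\\
-u(a)Q(a,S_e)/W_e, & x(a)\notin S_e .
\end{cases}
\]
Then $|c_e(a)|\le4d$. Writing $n_\nu(S)=F_\nu(S)-F_\nu(S^c)$ for the net flow, we have
\[
c_e\cdot z=n_{uz}(S_e)/W_e .
\]

Set $\tau=\theta\delta/(4d)$. Compute dyadic approximations $\tilde c_e$ and $\tilde u$ of $c_e$ and $u$, with absolute error at most $\tau/(2m)$ in each entry. Apart from its sign, each entry is a subtraction-free expression, so this takes polynomial time. Let
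\[
\Z=\bigl\{z\in[\theta,1]^m:\ |\tilde u\cdot z-1|\le\tau,\ \ |\tilde c_e\cdot z|\le\tau\ \text{ for all }e\in\T\bigr\}.
\]
The number and length of the coefficients are as claimed.

To prove (ii), let $\mu'=(1-\delta)\mu+\delta\mu^\circ\in\M$. Theorem~\ref{t:scale} and \eqref{e:center} give $\theta u\le\mu'\le u$. The vector $z=\mu'/u$ satisfies $u\cdot z=1$ and $c_e\cdot z=0$ exactly. It thus satisfies the $2d$ inequalities with slack at least $\tau/2$. This proves (ii), and also shows that $\Z$ is full-dimensional.

To prove (i), let $z\in\Z$ and $\nu=uz$. We have $\bigl||\nu|-1\bigr|\le2\tau\le\delta$, and $|n_\nu(S_e)|\le2\tau W_e$ for each $e$. Fix a non-empty proper subset $S\subset\X$, and let $\T_S$ be the set of tree edges that cross it. For a suitable choice of signs,
\[
\ind_S=\text{constant}+\sum_{e\in\T_S}\pm\,\ind_{S_e},
\]
as is seen by comparing increments along each tree edge. The net flow
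\[
n_\nu(S)=\sum_a\nu(a)\Bigl[\ind_S(x(a))-\sum_yQ(a,y)\ind_S(y)\Bigr]
\]
is linear in $\ind_S$ and vanishes on constant functions. Hence $|n_\nu(S)|\le2d\tau W$, where $W=\max_{e\in\T_S}W_e$.

The weight $W$ equals $u(a)q(a,y)$ for some $a$ and $y$, with $x(a)$ and $y$ on opposite sides of $S$. Since $z(a)\ge\theta$, it follows that $\max\{F_\nu(S),F_\nu(S^c)\}\ge\theta W$. Combining the two bounds gives
\[
|F_\nu(S)-F_\nu(S^c)|\le\tfrac12\delta\max\{F_\nu(S),F_\nu(S^c)\}.
\]
The ratio of the two flows is thus at most $1/(1-\delta/2)\le1+\delta$.
\end{proof}

\section{Optimal control}
\label{a:control}

\begin{proof}[Proof of Theorem~\ref{t:KL}]
Choose an integer $\Gamma\ge1$ of polynomial length with $\Gamma\ge\max|r|+\kappa\max\log(1/R_0)$. For $\nu>0$ we can write $\Phi(\nu)=\sum_x\nu(x)\varphi_x$, where
\[
\varphi_x=\sum_{a\in\A(x)}R_\nu(a)\Bigl[r(a)-\kappa\log\frac{R_\nu(a)}{R_0(a)}\Bigr],\qquad|\varphi_x|\le\Gamma .
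\]
The vectors $\nu$ and $\mu_\nu$ define the same policy. Theorem~\ref{t:polytope}~(i) and \eqref{e:repair} therefore give
\begin{equation}
|\Phi(\nu)-\eta(R_\nu)|\le4d\delta\Gamma,\qquad \nu=uz,\ z\in\Z .
\label{e:evaluate}
\end{equation}
Theorem~\ref{t:polytope}~(ii) and concavity give
\[
\max_{z\in\Z}\Phi(uz)\ge(1-\delta)\eta^*+\delta\Phi(\mu^\circ)\ge\eta^*-2\delta\Gamma .
\]

On $[\theta,1]^m$, the function $z\mapsto\Phi(uz)$ has partial derivatives
\[
u(a)\bigl[r(a)-\kappa\log(R_{uz}(a)/R_0(a))\bigr].
\]
We have $u\le1$ and $R_{uz}(a)\ge\theta\min u/m$, and the exponents of $u$ have polynomial length. The function and its gradient are consequently bounded by $2^{\rm poly}$, and can be evaluated to any absolute accuracy in polynomial time. A concave function with these properties can be maximized to any absolute accuracy over a full-dimensional rational polytope in polynomial time, by the ellipsoid method \cite[Section~4.3]{GLS}. When $\kappa=0$, a single linear program with rounded objective suffices. We obtain a rational $z\in\Z$ for which $\nu=uz$ satisfies
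\begin{equation}
\Phi(\nu)\ge\eta^*-3\delta\Gamma .
\label{e:nearopt}
\end{equation}

The entries of $\nu$ are floating-point numbers. By \eqref{e:evaluate} and \eqref{e:nearopt}, both $\eta(R_\nu)$ and $\Phi(\nu)$ are within $(4d+3)\delta\Gamma$ of $\eta^*$. Take $\delta$ so that this is at most $\eps/2$, and let $\hat\eta$ approximate $\Phi(\nu)$ within $\eps/2$.
\end{proof}

The remaining proofs use a standard device. For a strictly positive pmf $\iota$ on $\X$, the \emph{restarted model} has transition law $(1-\lambda)Q(a,\cdot)+\lambda\iota$, and is irreducible. A stationary policy with transition matrix $P$ in the original model has invariant pmf $\lambda\iota\sum_t(1-\lambda)^tP^t$ in the restarted model. Its average reward there is therefore
\begin{equation}
\sum_x\iota(x)v_\lambda(x).
\label{e:restart}
\end{equation}
Recall also that, for both criteria in Theorem~\ref{t:general}, one deterministic stationary policy is optimal from all initial states \cite{Put}.

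\begin{proof}[Proof of Theorem~\ref{t:general}]
For the discounted criterion, take $\iota$ with mass at least $1-\delta$ at the initial state. By \eqref{e:restart}, the optimal average reward of the restarted model is within $2\delta\|r\|_\infty$ of the required value. Theorem~\ref{t:KL} now applies.

For the average-reward criterion, let $p$ be the smallest non-zero entry of $Q$. Fix a deterministic stationary policy, with transition matrix $P$, reward vector $r$ and average-reward function $v$. Choose one state in each recurrent class, and let $\sigma\ge0$ be the hitting time of the chosen set. From any state this set is reached within $d$ steps with probability at least $p^d$, so that ${\sf E}_x[\sigma]\le dp^{-d}$. The function
\[
h(x)={\sf E}_x\sum_{t<\sigma}(r-v)(X_t)
\]
solves Poisson's equation $(I-P)h=r-v$, and $\|h\|_\infty\le2dp^{-d}\|r\|_\infty$. Since $Pv=v$,
\[
v_\lambda-v=\lambda[I-(1-\lambda)P]^{-1}(I-P)h
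=\lambda h-\lambda^2[I-(1-\lambda)P]^{-1}Ph .
\]
Hence $\|v_\lambda-v\|_\infty\le4\lambda dp^{-d}\|r\|_\infty$ for every such policy, and the same bound holds for the optimal values. A floating-point $\lambda$ of polynomial length makes this at most $\eps/2$, which reduces the problem to the discounted case.

To obtain a policy, treat the states in turn. For each action at the current state, compute within $\eps/(2d)$ the optimal value when that action is imposed. Then impose an action with the largest estimate. Each state costs at most $\eps/d$.
\end{proof}

\section{Equilibria}
\label{a:games}

We use the following result \cite[Proposition~2.2]{EY}. Suppose that an instance specifies a rational box and a map $G$ of the box into itself. Suppose that $G$ is computable in polynomial time at rational points, and has Lipschitz constant at most $2^{\rm poly}$. Then finding a rational $t$ with $\|G(t)-t\|_\infty\le\delta$ is in PPAD.

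It is enough that $G$ can be evaluated to any absolute accuracy in polynomial time. In that case it is replaced by the piecewise-linear interpolant of its rounded values on a sufficiently fine grid.

\begin{proof}[Proof of Theorem~\ref{t:Nash}]
Restart the game with $\iota$ uniform. When the other players use stationary strategies, each player faces an MDP with $\kappa=0$ and $|r|\le1$, in which every transition probability is at least $\lambda/d$. By \eqref{e:restart}, a policy that is $(\eps/d)$-optimal for this MDP is an $\eps$-best response from every initial state. Below, $c$ and $c'$ denote absolute constants, and $\delta\le1/(2d)$ is a power of two to be chosen at the end.

\smallskip\noindent\textbf{Good responses.}
Call $\nu>0$ \emph{$\alpha$-good} for an MDP if
\[
\nu\text{ is $(1+\alpha)$-balanced},\qquad\bigl||\nu|-1\bigr|\le\alpha,\qquad\sum_a\nu(a)r(a)\ge\eta^*-\alpha .
\]
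These conditions are linear inequalities, so the $\alpha$-good vectors form a convex set. If $\alpha\le1/(2d)$, then \eqref{e:repair} shows that $R_\nu$ is $(4d+1)\alpha$-optimal.

Let $n$ be the total number of actions, over all players and states. A vector $t\in\mathbb{R}^n$ specifies the profile with weights $2^{t(a)}$, and hence one MDP for each player. For rational $t$, apply the deterministic algorithm of Theorem~\ref{t:KL} to each of these MDPs, with parameter $\delta$ and $\Gamma=1$. Collect the resulting weights in a vector $\nu^t\in\mathbb{R}^n$. By Theorem~\ref{t:polytope} and \eqref{e:nearopt}, each player's part of $\nu^t$ is $3\delta$-good. Taking the smallest $\theta$ and the largest $K$ over the players, we also have
\begin{equation}
\theta\,\bmu^t(a)\le\nu^t(a)\le\min\{1,K\bmu^t(a)\},
\label{e:sandwich}
\end{equation}
where $\bmu^t$ refers to the MDP of the player who owns $a$.

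Always choosing $a$ at $x(a)$ shows that $\bmu^t(a)\ge\lambda/d$. Hence $\nu^t\in[2^{-T},1]^n$ for any integer $T\ge\log_2(d/(\theta\lambda))$. Fix such a $T$ of polynomial length.

\smallskip\noindent\textbf{Stability.}
Let $\xi=\delta/(2N)$, and suppose that $\|t-t'\|_\infty\le\xi$. The probabilities of any joint action under the two profiles agree within a factor $2^{2N\xi}\le1+\delta$. For each player, the two MDPs thus have transition laws that agree within a factor $1+\delta$, and rewards that differ by at most $\delta$. Lemma~\ref{t:repair}~(ii) shows that $\bmu^t$ and $\bmu^{t'}$ agree within a factor $3$, and that the optimal average rewards differ by at most $5d\delta$. Substitution in the definition of a good vector gives the following.

\smallskip
$(*)$ \emph{If $\nu$ is $\alpha$-good at $t'$, with $\alpha\le1$, and $\nu'$ agrees with $\nu$ within a factor $1+\delta$, then $\nu'$ is $(\alpha+cd\delta)$-good at $t$.}

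\smallskip\noindent\textbf{The fixed-point map.}
Triangulate $[-T,0]^n$ using the standard subdivision of the grid with spacing $\xi$. Write $t=\sum_j\alpha_jt_j$ in barycentric coordinates within its simplex, and define
\[
\tilde\nu^t=\sum_j\alpha_j\nu^{t_j},\qquad G(t)=\log_2\tilde\nu^t\quad\text{(entrywise)}.
\]
The map $G$ is continuous and takes $[-T,0]^n$ into itself. Since $\tilde\nu^t$ is a subtraction-free expression, $G$ can be evaluated to any absolute accuracy in polynomial time.

By \eqref{e:sandwich} and the stability of $\bmu^t$, the numbers $\nu^{t_j}(a)$ at the vertices of one simplex agree within a factor $3K/\theta$. Each barycentric coordinate has Lipschitz constant $2/\xi$. It follows that $G$ has Lipschitz constant $O(nK/(\theta\xi))$, which is $2^{\rm poly}$. Finding a rational $t$ with $\|G(t)-t\|_\infty\le\delta$ is therefore in PPAD.

\smallskip\noindent\textbf{Recovering an equilibrium.}
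Fix such a $t$. By $(*)$ and convexity, each player's part of $\tilde\nu^t$ is $(3\delta+cd\delta)$-good at $t$. The weights $2^t$ agree with $\tilde\nu^t$ within a factor $2^\delta\le1+\delta$, so $(*)$ applies to them as well. Round these weights to floating-point numbers $2^{t''}$ with $\|t''-t\|_\infty\le\xi$, and apply $(*)$ once more.

Each player's weights are now $c'd\delta$-good for the MDP defined by the weights of the others. Choosing $\delta$ to be a sufficiently small constant multiple of $\min\{\eps,1\}/d^3$ makes every strategy $(\eps/d)$-optimal in that MDP. The profile is then an $\eps$-equilibrium.
\end{proof}

\end{document}
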